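# The cohomology of the boundary of a hyperbolic group is not computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Epstein asked whether the Čech cohomology of the boundary of a hyperbolic group can be computed, and in particular whether one can decide if it is that of the 2-sphere. We answer both questions. In every positive degree it is undecidable whether the cohomology vanishes. The cohomological dimension of a torsion-free hyperbolic group is not computable, and Menger curve boundaries cannot be recognised. In contrast, 2-sphere and Sierpiński carpet boundaries can be recognised.

## 1. Introduction

Let Γ be a hyperbolic group with boundary ∂Γ. Bestvina and Mess [BM] proved that

$$\check H^n(\partial\Gamma)\cong H^{n+1}(\Gamma;\mathbb Z\Gamma),\tag{1}$$

where the left side is reduced integral Čech cohomology. They also proved that dim ∂Γ = cd Γ − 1 if Γ is torsion-free. Epstein asked whether the groups (1) can be computed from a presentation of Γ, and whether one can decide if they are those of $S^2$. See [Be2, §1] and [Ba2].

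**Previous results.** Gerasimov settled degree zero by giving an algorithm that computes the number of ends. Dahmani and Groves [DG] published a proof and extended it to groups hyperbolic relative to abelian subgroups. Building on their work, Barrett [Ba1] showed how to detect splittings over virtually cyclic subgroups and how to decide whether ∂Γ is a circle. He also answered a relative form of Epstein's question positively, for free groups with cyclic peripheral subgroups [Ba2].

For torsion-free groups, recognition of $S^2$ would follow from Cannon's conjecture together with [GMW]. Various questions about subgroups and quotients of hyperbolic groups are undecidable [BMS, BW]. To our knowledge, Epstein's question was open in every positive degree.

**New results.** The first theorem shows that the theorem of Gerasimov and Dahmani–Groves has no analogue in any higher degree.

**Theorem A.** *Fix $n\ge1$. No algorithm decides, from a finite presentation of a torsion-free hyperbolic group Γ, whether $\check H^n(\partial\Gamma)=0$. Moreover, there is such a group for which $H^2(\Gamma;\mathbb Z\Gamma)\cong\check H^1(\partial\Gamma)$ is not finitely generated as a $\mathbb Z\Gamma$-module.*

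So the cohomology cannot be computed as an abelian group, and as a module it need not have a finite presentation.

**Theorem B.** *There is a computable sequence of finite presentations of one-ended torsion-free hyperbolic groups $\Gamma_k$ such that:*

- *if the $k$-th Turing machine halts, then $\operatorname{cd}\Gamma_k=2$ and $\partial\Gamma_k$ is the Menger curve;*
- *otherwise $\operatorname{cd}\Gamma_k=3$ and $\dim\partial\Gamma_k=2$.*

Thus neither cd Γ nor dim ∂Γ is computable. Nor is the asymptotic dimension, which equals dim ∂Γ + 1 [BuL].

**Theorem C.** *There are algorithms that decide, from a finite presentation of a hyperbolic group Γ, possibly with torsion:*

1. *whether ∂Γ has the Čech cohomology of $S^2$, or equivalently is homeomorphic to $S^2$;*
2. *whether ∂Γ is a Sierpiński carpet.*

Theorem C does not use Cannon's conjecture. We do not settle whether cohomology spheres of dimension at least 3 can be recognised.

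**Method.** In §3 we show that surjectivity and injectivity are both undecidable for matrices over group rings of small cancellation groups. Surjectivity follows quickly from the Rips construction, while injectivity needs a new construction. In §§4–6 we use Davis's reflection trick to turn cokernels and kernels into boundary cohomology. Theorem C is proved in §7, independently of §§3–6.

## 2. Conventions and quoted results

Coefficients are integral unless stated otherwise. A *small cancellation group* is a group $G$ given by a finite $C'(1/6)$ presentation with no proper power relators. It is torsion-free and hyperbolic, and its presentation complex $X$ is aspherical.

A simplicial complex is *$k$-large* if it is flag and every cycle of length at least 4 and less than $k$ has a diagonal. *Flag-no-square* means 5-large. These properties pass to full subcomplexes and to covering spaces. For a set σ of vertices of $L$, we write $L-\sigma$ for the full subcomplex on the remaining vertices.

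We use the following results.

**(F1)** There is a procedure that halts exactly on finite presentations of hyperbolic groups, and returns a hyperbolicity constant δ [Pa]. The word problem is then solvable.

**(F2)** For $d$ at least a universal multiple of $\delta+1$, the Rips complex $\mathcal R=P_d(\Gamma)$ is contractible. The union $\mathcal R\cup\partial\Gamma$ is a compact absolute retract in which ∂Γ is a Z-set [BM].

**(F3)** If Γ is one-ended, then ∂Γ is a locally connected continuum without cut points [BM, Sw]. If Γ splits over a virtually cyclic (possibly finite) group, then ∂Γ is disconnected or has a cut pair [Bo1].

**(F4)** If dim ∂Γ = 1 and Γ does not split over a virtually cyclic group, then ∂Γ is a circle, a Sierpiński carpet or a Menger curve. If ∂Γ is a carpet, the double of Γ along its peripheral subgroups is hyperbolic with boundary $S^2$ [KK].

**(F5)** Every finite simplicial complex of dimension at most 3 has a flag-no-square subdivision [PS]. For $k\ge6$, connected $k$-large complexes are aspherical, and there are $k$-large closed orientable pseudomanifolds of every dimension [JS, §§4, 19].

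## 3. Two undecidable problems over group rings

The first result is the module form of an observation in [BMS].

**Proposition 3.1.** *From $k$ one can compute a small cancellation group $G$ and a finite presentation of a $\mathbb ZG$-module $M$ such that $M$ is free abelian, and $M=0$ if and only if the $k$-th Turing machine halts.*

*Proof.* The Adian–Rabin construction [LS, IV.4] gives a finitely presented group $Q$ that is trivial exactly when the machine halts. The Rips construction [Ri] gives a small cancellation group $G$ and a surjection $G\to Q$ whose kernel is generated by two explicit elements $a,b$.

The augmentation ideal $I_G$ is the cokernel of $C_2(\tilde X)\to C_1(\tilde X)$, so it has an explicit finite presentation. Put
$$M=I_G/\big(\mathbb ZG(a-1)+\mathbb ZG(b-1)\big).$$
This is the augmentation ideal of $\mathbb ZQ$. ∎

Matrices act on row vectors. For an $\ell^2$ relative of the next result, over products of lamplighter groups, see [Gr].

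**Proposition 3.2.** *From an instance of Post's correspondence problem one can compute a small cancellation group $G$ and a matrix $\Phi:\mathbb ZG^{56}\to\mathbb ZG^{8}$ with the following property. If the instance has no solution, then $\ker\Phi=0$. If it has a solution, then $\ker\Phi$ is a free module of infinite rank.*

*Proof.* We construct a finitely generated subgroup $N\le G$ with one defining relator for each candidate solution. The matrix will annihilate exactly the relators that correspond to solutions.

**Step 1: linear encoding.** An instance consists of pairs $(p_j,q_j)$, $1\le j\le m$, of nonempty words in the digits 1 and 2. A solution is a nonempty sequence of indices along which the concatenations of the $p_j$ and of the $q_j$ agree. Solvability is undecidable.

Write $\bar p$ for the integer with ternary expansion $p$. On $\mathbb Z^4$, with basis $e_0,\dots,e_3$, define
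$$T_je_0=T_je_1=e_1+\bar p_je_2+\bar q_je_3,\qquad T_je_2=3^{|p_j|}e_2,\qquad T_je_3=3^{|q_j|}e_3.$$
Let ℓ be the linear form taking the values $1,0,1,-1$ on $e_0,\dots,e_3$.

For a word $w=j_1\cdots j_k$, put $T_w=T_{j_1}\cdots T_{j_k}$. If $w$ is nonempty, then
$$T_we_0=e_1+\overline{p_{j_k}\cdots p_{j_1}}\,e_2+\overline{q_{j_k}\cdots q_{j_1}}\,e_3 .$$
Hence $\ell(T_we_0)=0$ exactly when the reverse of $w$ is a solution. Solutions can be concatenated, so there are either none or infinitely many.

**Step 2: the group $G$.** Let $A$ be free on $y_0,\dots,y_3$. Choose endomorphisms $\phi_j$ of $A$ with abelianisations $T_j$ as follows. Each of the $4m$ words $\phi_j(y_a)$ has the form
$$y_1^\alpha y_2^\beta y_3^\gamma\prod_{hK<k\le(h+1)K}y_1y_2^ky_1^{-1}y_2^{-k},$$
where $T_je_a=\alpha e_1+\beta e_2+\gamma e_3$, and each word uses a different $h\in\{1,\dots,4m\}$.

These words have length at least $K^2$. A subword that occurs at two different places in them or their inverses has length $O(K)$. Choose $K$ so large that such subwords have less than $1/100$ of the length of each word. The $4m$ words and $y_0$ then freely generate a free group. So each $\phi_j$ is injective, and
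$$\langle y_0\rangle*\phi_1(A)*\cdots*\phi_m(A)\le A.\tag{2}$$

Take seven copies $A_1,\dots,A_7$ of $A$, with bases $Y_1,\dots,Y_7$. Let $Y=\bigsqcup Y_i$, and let $b_i\in Y_i$ be the copy of $y_0$. Define
$$G=\langle\, Y,t_1,\dots,t_m\mid b_1b_2\cdots b_7=1,\ \ t_jyt_j^{-1}=\phi_j(y)\ \ (y\in Y,\ 1\le j\le m)\,\rangle .$$
Pieces of the first relator have length one. A piece of any other relator is cut by its at most two $t$-letters into at most three parts, each a single letter or a repeated subword as above. Thus $G$ is a small cancellation group.

**Step 3: the subgroup $N$.** For each word $w=j_1\cdots j_k$, possibly empty, put
$$u_{i,w}=\phi_{j_1}\circ\cdots\circ\phi_{j_k}(b_i),\qquad r_w=u_{1,w}\cdots u_{7,w}.$$
Let $N=\langle Y\mid r_w\text{ for all }w\rangle$. We show that $N$ embeds in $G$.

By (2) and induction on the length of $w$, the $u_{i,w}$ freely generate a subgroup $U_i\le A_i$. We have $U_i=\langle b_i\rangle*\phi_1(U_i)*\cdots*\phi_m(U_i)$, so (2) gives $U_i\cap\phi_j(A_i)=\phi_j(U_i)$.

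Let $B_w$ be the free group of rank six with formal generators $u_{1,w},\dots,u_{7,w}$ and relator $r_w$. Let $B$ be the free product of all the $B_w$. Each $U_i$ embeds in $B$. The group $N$ is the fundamental group of the star-shaped tree of groups with centre $B$, leaves $A_i$ and edge groups $U_i$.

Let $\phi_j$ act on $B$ by the shift $B_w\to B_{jw}$. This map is injective, and $U_i\cap\phi_j(B)=\phi_j(U_i)$. The resulting endomorphism of $N$ therefore takes reduced words in the tree of groups to reduced words, so it is injective.

In the HNN extension of $N$ along $\phi_1,\dots,\phi_m$, every $r_w$ is a conjugate of $b_1\cdots b_7$ modulo the HNN relations. This extension is therefore $G$, and $N\le G$.

**Step 4: an independence statement.** For $g\in N$, put
$$s(g,w)=\sum_{i=1}^7 g\,u_{1,w}\cdots u_{i-1,w}A_i\ \in\ \bigoplus_{i=1}^7\mathbb Z[N/A_i].$$
We claim that the elements $s(g,w)$ are linearly independent over $\mathbb Z$.

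First consider a nontrivial combination in which every $g$ lies in $B$. Let Θ be the graph with a base vertex $o$, a vertex $v_w$ for each $w$, and seven edges $f_{i,w}$ from $v_w$ to $o$, indexed by $i$ modulo 7. Identify $B$ with $\pi_1(\Theta,o)$ by $u_{i,w}=f_{i,w}^{-1}f_{i+1,w}$. Then $U_i=\pi_1\Theta_i$, where $\Theta_i$ is the union over $w$ of the edges $f_{i,w}$ and $f_{i+1,w}$.

Work in the universal covering tree, based at $\tilde o$. Since $B\cap A_i=U_i$, the cosets $gA_i$ with $g\in B$ correspond to the components of the preimage of $\Theta_i$. The pairs $(g,w)$ correspond to the lifts of the vertices $v_w$: take the lift joined to $g\tilde o$ by a lift of $f_{1,w}$. Under these correspondences, $s(g,w)$ is the sum of the seven subtrees through that lift.

Among the lifts occurring in our combination, choose one farthest from $\tilde o$. Five of its seven subtrees omit the edge leading towards $\tilde o$, so they contain no other occurring lift. Thus at least five cosets have nonzero coefficient.

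For a general combination, group the terms by the coset $gB$. In the Bass–Serre tree of $N$, the partial sum for $gB$ is supported on neighbours of the vertex $gB$, and involves at least five of them. Choose an occurring vertex $gB$ farthest from the vertex $B$. At most one of its neighbours is adjacent to another occurring vertex. So the total is nonzero, which proves the claim.

**Step 5: the matrix.** Let $\mathcal C$ be the Cayley graph of $(N,Y)$, and let $\mathcal C_i$ be the subgraph of $Y_i$-edges. Define $\theta_i:C_1(\mathcal C)\to\mathbb ZN$ as follows. The edge from $g$ to $gy$ maps to $\ell(e_a)g$ if $y$ is the copy of $y_a$ in $Y_i$, and to zero if $y\notin Y_i$. For $c\in C_1(\mathcal C)$ and $d_i\in C_1(\mathcal C_i)$, put
$$\Phi(c,d_1,\dots,d_7)=(\partial c,\ \partial d_1-\theta_1c,\ \dots,\ \partial d_7-\theta_7c).$$
This is an explicit $56\times8$ matrix over $\mathbb ZN$.

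The graph $\mathcal C_i$ is a forest whose components are the cosets of $A_i$. Hence $\ker\Phi$ is isomorphic to the kernel of the map
$$\theta:Z_1(\mathcal C)\to\bigoplus_i\mathbb Z[N/A_i]$$
induced by the $\theta_i$. The cycles $g[r_w]$ traced by the relators generate $Z_1(\mathcal C)$, and
$$\theta(g[r_w])=\ell(T_we_0)\,s(g,w).\tag{3}$$

Formula (3) holds for any linear form in place of ℓ. The sum of the coordinates is positive on every $T_we_0$. Using that form and Step 4, we see that the $g[r_w]$ are a basis of $Z_1(\mathcal C)$.

Returning to ℓ, we conclude that $\ker\theta$ is free over $\mathbb ZN$ on those $[r_w]$ with $\ell(T_we_0)=0$. Since $\mathbb ZG$ is free over $\mathbb ZN$, the kernel of Φ over $\mathbb ZG$ is free on the same set. Step 1 completes the proof. ∎

## 4. A hyperbolic reflection trick

Let $G$ be a small cancellation group. A *nerve over $G$* is a flag-no-square complex $L$ with a free cocompact simplicial $G$-action, such that adjacent vertices lie in different orbits.

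Let $S$ be the vertex set of $L$. Let $W$ be the right-angled Coxeter group generated by $S$, in which adjacent vertices commute. For a set $T$ of vertices, or a full subcomplex $T$, let $W_T$ be the subgroup it generates. Define
$$\hat\Gamma_L=W\rtimes G,\qquad \Gamma_L=\ker\big(\hat\Gamma_L\to(\mathbb Z/2)^{S/G}\big),$$
where $G$ maps trivially and each vertex maps to the basis vector of its orbit.

To present $\hat\Gamma_L$, add to the presentation of $G$ one involution for each orbit of vertices and one commutator for each orbit of edges. The Reidemeister–Schreier method then computes a presentation of $\Gamma_L$.

This is Davis's reflection trick [Da1, Ch. 11]. Belegradek [Bel] obtained relative hyperbolicity for a different version of it, using hyperbolization.

**Lemma 4.1.** *The group $\hat\Gamma_L$ is hyperbolic, and $W_T$ is quasiconvex in it for every finite $T\subset S$.*

*Proof.* The Cayley graph $\mathcal G$ of $(W,S)$ is the 1-skeleton of a CAT(0) cube complex of dimension $D=\dim L+1$. The group $\hat\Gamma_L$ acts on $\mathcal G$. It is transitive on vertices, with stabiliser $G$, and it has finite edge stabilisers and finitely many orbits of edges.

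*The graph $\mathcal G$ is hyperbolic.* Suppose each hyperplane in one family crosses each hyperplane in another, and both families have more than $D$ members. Then each family contains two disjoint hyperplanes. The four corresponding reflections generate $D_\infty\times D_\infty$. This is impossible, because each $W_T$ with $T$ finite is hyperbolic by the Gromov–Moussong criterion [Da1, Ch. 12].

Now take four vertices. For the three ways of dividing them into two pairs, let $a\ge b\ge c$ be the numbers of hyperplanes separating one pair from the other. Hyperplanes belonging to different divisions cross, so $b\le D$. The two largest distance sums in Gromov's four-point condition differ by $2(b-c)\le2D$.

*The graph $\mathcal G$ is fine.* This means that each edge lies in finitely many embedded circuits of any given length. The labels of an embedded circuit span a connected subgraph of $L$, because an embedded circuit in the Cayley graph of a free product stays in one coset of one factor. As $L$ is locally finite, fineness follows.

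By Bowditch's definition [Bo2], $\hat\Gamma_L$ is hyperbolic relative to $G$. Since $G$ is hyperbolic, so is $\hat\Gamma_L$ [Os, Cor. 2.41]. Finally, $W_T$ embeds isometrically in $\mathcal G$ and the orbit map $\hat\Gamma_L\to\mathcal G$ is Lipschitz. So $W_T$ is undistorted. ∎

For $w\in W$, put $\operatorname{In}(w)=\{s\in S:|ws|<|w|\}$. This is a simplex of $L$, except that it is empty for $w=1$. The element $w$ is the unique longest element of $wW_{\operatorname{In}(w)}$.

The next formula is Davis's [Da2]. Since $S$ is infinite here, we include a proof, following the method of [DDJO].

**Lemma 4.2.** *Let $E$ be a contractible free cocompact $G$-CW complex containing the barycentric subdivision of $L$ as an invariant subcomplex. Then $\Gamma_L$ is torsion-free, $\operatorname{cd}\Gamma_L\le\dim E$, and as abelian groups*
$$H^j(\Gamma_L;\mathbb Z\Gamma_L)\cong\bigoplus_{w\in W}H^j_c\big(E,\,L-\operatorname{In}(w)\big).\tag{4}$$
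*The projection to the summand $H^j_c(E,L)$ is equivariant with respect to $\Gamma_L\to G$.*

*Proof.* Let $E_s$ be the closed star of $s$ in the barycentric subdivision of $L$, and let $S(x)=\{s:x\in E_s\}$. Form
$$\mathcal U=(W\times E)/\!\sim,\qquad (w,x)\sim(w',x)\iff w^{-1}w'\in W_{S(x)}.$$
The space $E$ is homotopy equivalent, relative to $L$, to the cone on $L$. So $\mathcal U$ is homotopy equivalent to the Davis complex of $W$, which is contractible.

The group $\hat\Gamma_L$ acts cocompactly on $\mathcal U$. Its cell stabilisers are trivial or conjugate to groups $W_T$ with $T$ a simplex, and these inject into $(\mathbb Z/2)^{S/G}$. Thus $\Gamma_L$ acts freely. This proves the first two assertions and identifies the left side of (4) with $H^j_c(\mathcal U)$ [Br, VIII.7].

Pulling back to $W\times E$ gives
$$C^*_c(\mathcal U)=\bigoplus_e(\mathbb ZW)^{S(e)}\otimes e^*\ \subset\ \mathbb ZW\otimes C_c^*(E).$$
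Here $e$ ranges over the open cells of $E$, and $(\mathbb ZW)^T$ denotes the elements invariant under right multiplication by $W_T$.

Let $\beta_w$ be the sum of the elements of $wW_{\operatorname{In}(w)}$. It equals $w$ plus shorter terms, so the $\beta_w$ form a basis of $\mathbb ZW$. Those with $\operatorname{In}(w)\supset T$ form a basis of $(\mathbb ZW)^T$. Indeed, a longest $w$ in the support of an invariant element satisfies $\operatorname{In}(w)\supset T$, so we may subtract a multiple of $\beta_w$ and induct.

Consequently, as cochain complexes,
$$C_c^*(\mathcal U)=\bigoplus_w\beta_w\otimes C_c^*\Big(E,\bigcup_{s\notin\operatorname{In}(w)}E_s\Big).$$
The union shown properly deformation retracts to $L-\operatorname{In}(w)$, which gives (4).

The sign character of $W$ kills every $\beta_w$ with $w\ne1$, so it induces the projection to the summand $w=1$. It is $G$-invariant and trivial on $W\cap\Gamma_L$. This proves equivariance. ∎

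## 5. Cokernels as top-dimensional cohomology

Fix $n\ge2$.

**Lemma 5.1.** *For each $s\ge1$ one can compute a finite $n$-dimensional flag-no-square complex $P$ and vertices $v_1,\dots,v_s$, at pairwise distance at least 7, such that $H^n(P)\ne0$ and $H^n(P-v_j)=0$ for all $j$. If $n=2$, one can take $P$ to be a 2-sphere.*

*Proof.* The conditions can be checked, so it suffices to prove existence. Take a $7s$-large closed orientable $n$-pseudomanifold from (F5). Let $P$ be a minimal full subcomplex with $H^n(P)\neq0$. Then $H^n(P-v)=0$ for every vertex $v$.

The complex $P$ is connected, aspherical and not contractible, so it is not simply connected. A shortest essential cycle has length at least $7s$ and is isometrically embedded in the 1-skeleton. Choose the $v_j$ on this cycle.

For $n=2$, start with a triangulated sphere having $s$ vertices far apart, and subdivide it using (F5). Subdivision does not decrease distances between the original vertices. ∎

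**Proposition 5.2.** *From a small cancellation group $G$ and a finitely presented $\mathbb ZG$-module $M$, one can compute a nerve $L$ over $G$ and a nonzero abelian group $C$ such that $\operatorname{cd}\Gamma_L\le n+1$ and*
$$H^{n+1}(\Gamma_L;\mathbb Z\Gamma_L)=0\iff M\otimes_{\mathbb Z}C=0.$$

*Proof.* **Normalising the presentation.** We arrange that $M$ has generators $x_1,\dots,x_r$ and relations
$$\sum_{i\in I_j}g_{ij}x_i=0\qquad(1\le j\le s),\tag{5}$$
where $g_{ij}\in G$ and $I_j$ is a nonempty subset of $\{1,\dots,r\}$. To do this, write each original relation as a sum of terms $\pm gx$. For each term, introduce new generators $x',x''$ with $x+x'=0$ and $x'+x''=0$. Replace the term by $gx'$ if its sign is negative, and by $gx''$ otherwise.

**The complex $L$.** Take $P$ from Lemma 5.1. Put $C=H^n(P)$, let $\Lambda_j$ be the link of $v_j$, and let $P_i=P-\{v_j:i\in I_j\}$. Form $L$ from the complexes $G\times P_i$ and $G\times\Lambda_j$ by identifying
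$$(g,z)\in G\times\Lambda_j\quad\text{with}\quad(gg_{ij},z)\in G\times P_i\qquad(i\in I_j).$$
Call the copies of the $P_i$ *blocks* and the copies of the $\Lambda_j$ *seams*. Distinct seams are at distance at least 5. Each $\Lambda_j$ is full in $P$, so blocks are full in $L$. The natural map $L\to P$ is $G$-invariant and injective on simplices, so adjacent vertices lie in different orbits.

We check that $L$ is flag-no-square. Each block is, so consider a clique or 4-cycle that is not contained in a block. It meets exactly one seam, a copy of some $\Lambda_j$. It has two vertices $a,c$ off that seam which lie in different blocks. These are not adjacent, so we have a 4-cycle $a,b,c,d$ with $b,d$ in the seam. Now $a,b,v_j,d$ gives a 4-cycle in $P$, and $a$ is not adjacent to $v_j$. Hence $b$ and $d$ are adjacent.

**The top cohomology of $L$.** Let Λ be the union of the seams. It has dimension less than $n$, so there is an exact sequence
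$$H^{n-1}_c(\Lambda)\to H^n_c(L,\Lambda)\to H^n_c(L)\to0.$$
The stars of the $v_j$ are disjoint and contractible, and $n\ge2$. By excision, $H^n$ of a block relative to its seams is therefore $C$. Thus $H^n_c(L,\Lambda)=\mathbb ZG^r\otimes C$.

For each block attached to a seam, the coboundary $H^{n-1}(\Lambda_j)\to C$ is the Mayer–Vietoris connecting map for $P=(P-v_j)\cup\operatorname{star}(v_j)$. It does not depend on the block, and it is onto because $H^n(P-v_j)=0$. Hence the image of $H^{n-1}_c(\Lambda)$ is spanned by the translates of the relations (5), tensored with $C$. So
$$H_c^n(L)\cong M\otimes C.$$

**The group.** Consider the bipartite incidence graph of blocks and seams. Map $L$ simplicially to it by sending the vertices of each seam to that seam, and every other vertex to its block. Since $G$ acts freely on this graph, we obtain an equivariant map $L\to\tilde X^{(1)}$. We may take this map to be cellular on the barycentric subdivision.

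Let $E$ be the mapping cylinder of $L\to\tilde X^{(1)}\subset\tilde X$. It has dimension $n+1$ and is properly homotopy equivalent to the contractible 2-complex $\tilde X$. So $H^{n+1}_c(E)=0$. The restriction $H^n_c(E)\to H^n_c(L)$ factors through the cohomology of a graph, so it is zero. Therefore
$$H_c^{n+1}(E,L)\cong H_c^n(L)\cong M\otimes C.$$
Since $\dim L=n$, every $H_c^{n+1}(E,L-\sigma)$ is a quotient of this group. Lemma 4.2 now gives the result. ∎

**Proof of Theorem A for $n\ge2$.** Apply Proposition 5.2 to the modules of Proposition 3.1. They are free abelian, so $M\otimes C=0$ exactly when $M=0$. The group $\Gamma_L$ is torsion-free and hyperbolic by §4. By (1), $\check H^n(\partial\Gamma_L)=0$ exactly when the $k$-th machine halts. ∎

**Proof of Theorem B.** Use the same modules, with $n=2$ and $P$ a sphere. We may assume $r\ge2$ in (5). Before constructing $L$, enlarge the presentation as follows.

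- For each ordered pair $i\neq i'$, and each $g$ equal to 1 or a generator of $G$, add a new generator $z$ and the relation $z+x_i+gx_{i'}=0$.
- Add generators $z_1,z_2,z_3$ and the relations $z_1+x_1=0$, $z_2+x_1=0$ and $z_1+z_2+z_3=0$.

This does not change $M$. Now every block contains a seam, the incidence graph is connected, and there are three blocks meeting pairwise in exactly one common seam.

Put $\Gamma_k=\Gamma_L$. It has the same boundary as $\hat\Gamma_L$.

*There are no splittings over virtually cyclic groups.* By Andreev's theorem, $P$ is dual to a compact right-angled polyhedron in $\mathbb H^3$. The group $W_{P_i}$ is generated by the reflections in all its faces except a nonempty set of pairwise disjoint ones. It acts cocompactly on a convex subset of $\mathbb H^3$ with nonempty totally geodesic boundary. So its boundary is a Sierpiński carpet, and each of its seam groups is a cocompact Fuchsian group whose limit set is a peripheral circle.

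Let $\hat\Gamma_L$ act on a tree without inversions and with virtually cyclic edge stabilisers. By (F3), each block group fixes a vertex. A seam group is not virtually cyclic, so it fixes only one vertex. As the incidence graph is connected, all block groups fix the same vertex. This is the unique vertex fixed by the normal subgroup $W$, so $\hat\Gamma_L$ fixes it. Hence $\hat\Gamma_L$ does not split over a virtually cyclic group. In particular it is one-ended.

*The boundary is not planar.* Limit sets of quasiconvex subgroups meet in the limit set of their intersection [GMRS], and $W_T\cap W_{T'}=W_{T\cap T'}$. The three blocks above therefore give three carpets meeting pairwise exactly in a common peripheral circle.

Choose three points on this circle. Each carpet contains a tripod that has these points as endpoints and otherwise misses the circle. (Collapse the other complementary discs to points, and choose the tripod in the resulting disc so that it avoids these countably many points.) The three tripods form a copy of $K_{3,3}$.

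*The dimension.* The number $\operatorname{cd}\Gamma_k$ is the top degree in which $H^*(\Gamma_k;\mathbb Z\Gamma_k)$ is nonzero [Br, VIII.6.7]. It is at least 2, since $\Gamma_k$ contains a surface group. By Proposition 5.2 it is 2 if the machine halts, and 3 otherwise. In the first case the boundary is one-dimensional and not planar, so it is the Menger curve by (F4). ∎

## 6. Kernels as first cohomology

**Proposition 6.1.** *From a small cancellation group $G$ and a matrix $\Phi:\mathbb ZG^a\to\mathbb ZG^b$, one can compute a nerve $L$ over $G$ such that, as abelian groups,*
$$H^2(\Gamma_L;\mathbb Z\Gamma_L)\cong\bigoplus_{w\in W}\ker\Phi .$$
*If the left side is finitely generated over $\mathbb Z\Gamma_L$, then $\ker\Phi$ is finitely generated over $\mathbb ZG$.*

*Proof.* Let $*$ denote transposition combined with $g\mapsto g^{-1}$. Put $\mu=\Phi\Phi^*$ and $\lambda=\mu+\mu^*=2\Phi\Phi^*$. The coefficient of 1 in $v\Phi\Phi^*v^*$ is the sum of the squares of the coefficients of $v\Phi$. Hence $\ker\lambda=\ker\Phi$.

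**A 4-manifold with intersection form λ.** We use Wall's realisation construction [Wa, proof of Theorem 5.8]. Thicken the presentation complex $X$ to a compact oriented 4-manifold $V_0\simeq X$ with handles of index at most 2. The map $\pi_1(\partial V_0)\to G$ is onto.

Start with a zero-framed unlink of $a$ components in a ball in $\partial V_0$. Write each $\mu_{ij}$ as a sum of terms $\pm g$. For each term, push an arc of component $i$ along a path representing $g$ and once through component $j$, with the given sign. Carry the framings along. Attach 2-handles along the resulting framed link to obtain $V$.

The attaching curves are null-homotopic, so $\pi_1V=G$. The discs spanning the unlink, the trace of the homotopy and the cores of the handles together form immersed spheres $F_1,\dots,F_a$ with trivial normal bundles. Since $\tilde V_0$ is contractible, their lifts are a $\mathbb ZG$-basis of $H_2(\tilde V)$.

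Each crossing gives one double point. It contributes $\pm g$ to the $(i,j)$ entry of the equivariant intersection matrix and $\pm g^{-1}$ to the $(j,i)$ entry. So this matrix is λ.

Give the closed 3-manifold $\partial V$ a flag-no-square triangulation using (F5), and let $L=\partial\tilde V$. This is a nerve over $G$. The construction is effective: the framed link is explicit, and a flag-no-square subdivision can be found by search.

**The cohomology.** Attach 3-cells equivariantly to $\tilde V$ along the spheres $gF_i$. The resulting complex $E$ is contractible. The triple $(E,\tilde V,L)$ gives an exact sequence
$$0\to H^2_c(E,L)\to H^2_c(\tilde V,L)\to H^3_c(E,\tilde V).$$
The last map evaluates a class on the attaching spheres. Under Poincaré–Lefschetz duality, $H_c^2(\tilde V,L)\cong H_2(\tilde V)=\mathbb ZG^a$, and this map becomes $v\mapsto v\lambda$. Thus $H^2_c(E,L)\cong\ker\Phi$ as $G$-modules.

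Let σ be a simplex of $L$. The complement of the closed simplex σ deformation retracts to $L-\sigma$. Duality in the 3-manifold $L$ gives
$$H^j_c(L,L-\sigma)\cong H_{3-j}(\sigma)=0\qquad(j=1,2).$$
Therefore $H^2_c(E,L-\sigma)\cong H^2_c(E,L)$. Both assertions now follow from Lemma 4.2. ∎

**End of the proof of Theorem A.** Apply Proposition 6.1 to the matrices of Proposition 3.2. If the instance of Post's problem has no solution, then $\check H^1(\partial\Gamma_L)=0$. If it has a solution, then $\check H^1(\partial\Gamma_L)$ is not finitely generated as a module, and in particular is nonzero. ∎

## 7. Recognising the sphere and the carpet

Let Γ be a hyperbolic group and put $Z=\partial\Gamma$. One-endedness is decidable [DG], so we assume that Γ is one-ended. A property is *semidecidable* if some procedure halts exactly when it holds. We show that three properties are semidecidable:

- $Z$ is homeomorphic to $S^2$;
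- $Z$ does not embed in $S^2$;
- $\check H^1(Z)\ne0$.

We then show that at least one of them always holds.

### 7.1. A certificate for the sphere

The implication (ii)⇒(i) below goes back to Bestvina and Mess [BM, Be1]. We give a proof that allows torsion. Like [BeL], it uses the Kline–Bing theorem [Bi]: a nondegenerate locally connected continuum is a 2-sphere if every simple closed curve separates it and no pair of points does.

**Lemma 7.1.** *The following are equivalent, and they are semidecidable.*

*(i) $Z$ is homeomorphic to $S^2$.*

*(ii) $Z$ has the Čech cohomology of $S^2$.*

*(iii) For some character $\omega:\Gamma\to\{\pm1\}$, the $\mathbb Q\Gamma$-complexes $C_c^{3-*}(\mathcal R;\mathbb Q)\otimes\omega$ and $C_*(\mathcal R;\mathbb Q)$ are chain homotopy equivalent.*

*Proof.* The maps and homotopies in (iii) are specified by finite data, and the required identities can be checked using the word problem. So (iii) is semidecidable.

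Clearly (i) implies (ii). Assume (ii), and let ω describe the action of Γ on $H^3_c(\mathcal R)\cong\mathbb Z$. Both complexes in (iii) are then bounded complexes of projective modules whose only homology is the trivial module $\mathbb Q$ in degree zero. This gives (iii).

Assume (iii), and use rational coefficients for the rest of the proof. Then $\check H^1(Z)=H^2_c(\mathcal R)=0$. Suppose two points separate $Z$. As there are no cut points, $Z$ is then a union of two continua meeting exactly in these points. Mayer–Vietoris gives $\check H^1(Z)\neq0$, a contradiction.

Now let $J\subset Z$ be a simple closed curve. Let $D^*$ and $D_*$ be the complexes of possibly infinite simplicial cochains and chains on $\mathcal R$ whose supports do not accumulate on $J$. The maps and homotopies in (iii) move supports a bounded distance, so they extend to these complexes. Hence $H_1(D_*)\cong H^2(D^*)$.

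Let $O$ range over the open neighbourhoods of $J$ in $\mathcal R\cup Z$. Simplices become small near $Z$, so (F2) gives
$$H^2(D^*)=\varinjlim H^2(\mathcal R,O\cap\mathcal R)=\varinjlim H^1(O\cap\mathcal R)=\varinjlim H^1(O)=\check H^1(J)\ne0.$$
It remains to show that $H_1(D_*)=0$ if $Z\setminus J$ is connected.

Let $c\in D_1$ be a cycle. By local connectedness, the limit set of its support lies in a continuum $K\subset Z\setminus J$. Let $Y$ be the set of vertices on geodesics from 1 to points of $K$ or to vertices of the support of $c$. Let $Q\subset\mathcal R$ be the full subcomplex on $Y$. Its limit set is $K$. Rips's contraction moves vertices along geodesics towards 1, so it also shows that $Q$ is contractible [BH, III.Γ.3.23].

Fix a ball about 1. Two vertices of $Y$ with sufficiently large Gromov product can be joined in $Q$ outside that ball: descend along their geodesics until the two are adjacent in $\mathcal R$. Since $K$ is compact and connected, it follows that $Q$ is one-ended.

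Thus $H^1_c(Q)=0$. Its dual, the first locally finite homology group of $Q$, also vanishes. So $c$ bounds a locally finite chain in $Q$, and this chain lies in $D_2$.

Hence every simple closed curve separates $Z$, and (i) follows. ∎

### 7.2. Effective local connectedness

Write $(p|q)_g$ for the Gromov product based at $g$, omitting $g$ when $g=1$. Let $\Sigma_R\subset\Gamma$ be the sphere of radius $R$ about 1. By (F1) and standard hyperbolic geometry [BH, III.H], we can compute an integer $\kappa\ge1$, a universal multiple of $\delta+1$, with the following properties. Say that $x\in\Sigma_R$ is *near* $p$ if $(x|p)\ge R-\kappa$.

- **(G1)** $(p|r)\ge\min\{(p|q),(q|r)\}-\kappa$ on $\Gamma\cup Z$.
- **(G2)** Every point of $Z$, and every group element of length at least $R$, has a vertex of $\Sigma_R$ near it. Every vertex of $\Sigma_R$ is near a point of $Z$.
- **(G3)** $(\xi|\eta)_g$ differs by at most κ from $|g|+(\xi|\eta)-(\xi|g)-(\eta|g)$.
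- **(G4)** For distinct $\xi,\eta\in Z$ there is $g\in\Gamma$ with $(g\xi|g\eta),(g\xi|g),(g\eta|g)\le\kappa$.
- **(G5)** For $\varepsilon=1/(10\kappa)$, there is a metric ρ on $Z$ with $\frac12e^{-\varepsilon(\xi|\eta)}\le\rho(\xi,\eta)\le e^{-\varepsilon(\xi|\eta)}$.

For the second part of (G2), use a bi-infinite geodesic through the vertex. For (G4), let $g^{-1}$ be a centre of the triangle $1,\xi,\eta$.

If $x,y\in\Sigma_R$ are near $p,q$ respectively, and $r\in\Gamma\cup Z$, then (G1) gives
$$\big|(x|r)-\min\{(p|r),R\}\big|\le2\kappa,\qquad\big|(x|y)-\min\{(p|q),R\}\big|\le4\kappa.\tag{6}$$

A *chain* in $\Sigma_R$ is a finite sequence $(x_i)$ with $(x_i|x_{i+1})\ge R-4\kappa$. Sampling a path in $Z$ finely enough and taking near vertices gives a chain, by (6). We say that this chain *follows* the path.

The next lemma is an effective form of linear connectedness [BK]. It uses the rescaling idea of [BM, DG].

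**Lemma 7.2.** *One can compute an integer $c\geq 0$ such that any $\xi,\eta\in Z$ are joined by a path whose points ζ all satisfy $(\xi|\zeta)\ge(\xi|\eta)-c$.*

*Proof.* For an integer $r\geq0$, put $R=2r+30\kappa$ and consider the following decidable condition.

> $(\ast_r)$ Whenever $z\in\Gamma$ has $|z|\le R$ and $x,y\in\Sigma_R$ satisfy $(x|z),(y|z)\le5\kappa$, there is a chain $(x_i)$ from $x$ to $y$ with $(x_i|z)\le r$ for all $i$.

*The condition holds for large $r$.* We claim there is $r_0$ such that, for every $z\in\Gamma$, any $\xi,\eta\in Z$ with $(\xi|z),(\eta|z)\le7\kappa$ are joined by a path in $\{\zeta:(\zeta|z)\le r_0\}$.

If not, take counterexamples $(z_k,\xi_k,\eta_k)$ for $r_0=k$. Then $|z_k|\to\infty$. After passing to a subsequence, $z_k$ converges to some $z_\infty\in Z$, while $\xi_k$ and $\eta_k$ converge to points different from $z_\infty$. By (F3), for large $k$ the points $\xi_k,\eta_k$ are joined by paths in a fixed compact subset of $Z\setminus\{z_\infty\}$. The products $(\zeta|z_k)$ are uniformly bounded on that subset, a contradiction.

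By the claim, (G2) and (6), condition $(\ast_r)$ holds for $r\ge r_0+2\kappa$. Find an $r$ satisfying it by search, and let $N=|\Sigma_R|$.

*Subdividing a pair.* Let $\xi\ne\eta$, and take $g$ as in (G4). Put $z=g$ if $|g|\le R$. Otherwise let $z\in\Sigma_R$ be near $g$. By (6), condition $(\ast_r)$ applies to vertices near $g\xi$ and $g\eta$. It gives a chain with at most $N$ steps.

Replace the vertices of this chain by boundary points $g\xi=\zeta_0,\dots,\zeta_k=g\eta$ that they are near. By (6),
$$(\zeta_i|\zeta_{i+1})\ge R-8\kappa,\qquad(\zeta_i|g)\le r+4\kappa.$$
By (G3), $(\zeta_i|\zeta_{i+1})_g\ge|g|+13\kappa$, whereas $(g\xi|g\eta)_g\le|g|+2\kappa$. Translating by $g^{-1}$, we join ξ to η in at most $N$ steps, each with Gromov product at least $(\xi|\eta)+1$.

*Constructing the path.* Repeat this subdivision on every step, indefinitely. The steps at stage $k$ have ρ-length at most $e^{-\varepsilon((\xi|\eta)+k)}$. We obtain a uniformly continuous map on the $N$-adic rationals in $[0,1]$. It extends to a path from ξ to η that stays within distance $Ne^{-\varepsilon(\xi|\eta)}/(1-e^{-\varepsilon})$ of ξ. By (G5), any $c$ with $e^{\varepsilon c}>2N/(1-e^{-\varepsilon})$ works. ∎

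For $x\in\Sigma_R$, choose $\xi_x\in Z$ with $x$ near $\xi_x$, and put
$$O_x=\{\zeta\in Z:(\zeta|x)\ge R-c-9\kappa\}.$$
By (G1) and (G2), the interiors of these sets cover $Z$. Call $x,y\in\Sigma_R$ *distant* if $(x|y)<R-c-10\kappa$. In that case $O_x\cap O_y=\emptyset$, by (G1).

By (6) and Lemma 7.2, every chain $(x_i)$ is *realised* by a path through the points $\xi_{x_i}$ whose $i$-th segment lies in $O_{x_i}$.

**Lemma 7.3.** *The following properties are semidecidable: (a) $Z$ does not embed in $S^2$; (b) $\check H^1(Z)\neq0$.*

*Proof.* (a) Search for a radius $R$, a graph $\Theta\in\{K_5,K_{3,3}\}$, a map from its vertices to $\Sigma_R$, and for each edge a chain joining the images of its endpoints. Require that vertices on the chains of disjoint edges are always distant.

Realising these chains gives a map $\Theta\to Z$ under which disjoint edges have disjoint images. By the Hanani–Tutte theorem [Tu], there is no such map to $S^2$. So $Z$ does not embed in $S^2$.

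Conversely, suppose $Z$ does not embed in $S^2$. Claytor's theorem [Cl] says that a locally connected continuum without cut points either embeds in $S^2$ or contains $K_5$ or $K_{3,3}$. Gromov products between points on disjoint edges of this embedded graph are bounded. For large $R$, chains following its edges therefore meet the requirement.

(b) Search for a radius $R$, a function $f:\Sigma_R\to\mathbb Q/\mathbb Z$ and a closed chain. Require that $f(x)$ and $f(y)$ are within $1/10$ unless $x,y$ are distant. Require also that $f$ has nonzero winding number along the chain, where consecutive values are joined by short arcs.

Given these data, average the values $f(x)$ using a partition of unity subordinate to the interiors of the $O_x$. This gives a continuous map $F:Z\to\mathbb R/\mathbb Z$ that is within $1/10$ of $f(x)$ on $O_x$. It has nonzero degree on a loop realising the chain. Hence $\check H^1(Z)=[Z,S^1]\ne0$.

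Conversely, an essential map $F:Z\to\mathbb R/\mathbb Z$ has nonzero degree on some loop, since $Z$ is connected and locally path connected. Let $f(x)$ be a rational value within $1/100$ of $F(\xi_x)$, and take a chain following the loop. By (6) and uniform continuity, these data meet the requirements for large $R$. ∎

### 7.3. Proof of Theorem C

Suppose that $Z$ is a proper subset of $S^2$. Then it has empty interior. Otherwise, since every Γ-orbit is dense, $Z$ would be a closed surface, and hence all of $S^2$. In particular $\dim Z=1$.

A nondegenerate locally connected continuum without cut points contains a simple closed curve. Both sides of such a curve meet $S^2\setminus Z$. So $S^2\setminus Z$ is disconnected, and $\check H^1(Z)\neq0$ by Alexander duality.

**The sphere.** Run the three searches of Lemmas 7.1 and 7.3 in parallel. If $Z\cong S^2$, the first halts and the other two do not. If not, the first does not halt, and by the argument above one of the other two does. This proves part 1.

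**The carpet.** Using [Ba1] and part 1, decide whether Γ splits over a virtually cyclic group and whether $Z$ is a circle or a 2-sphere. In each of these cases $Z$ is not a carpet. In the remaining case, (F4) shows that $Z$ is a carpet if and only if it embeds in $S^2$.

Now run two searches in parallel. The first is that of Lemma 7.3(a). The second looks for a hyperbolic group $\Gamma'$ with boundary $S^2$, together with homomorphisms $\Gamma\to\Gamma'\to\Gamma$ whose composite is the identity. These data can be enumerated by (F1) and part 1.

If the second search halts, then Γ is undistorted in $\Gamma'$, so $Z$ embeds in $S^2$ and is a carpet. Conversely, if $Z$ is a carpet, the double in (F4) retracts to Γ, so the second search halts. Thus exactly one of the two searches halts, and this decides the question. ∎
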